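# Escape of mass for nonlinear random Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and statement of the theorem
2. Four sites acting as a control
3. Choice of the controls
4. Response of a damped half-line
5. Extremal wells and standing waves
6. Filling and emptying a well
7. Proof of the theorem
8. Appendix: localization estimates

## 1. Introduction and statement of the theorem

*The nonlinear random Schrödinger equation.*

We study
$$i\partial_tu=(\epsilon\Delta+V)u+\delta|u|^{2p}u\tag{1.1}$$
on $\mathbb Z\times[0,\infty)$. Here $0<\epsilon\ll1$, $\delta>0$, $p$ is a positive integer and $(\Delta u)_x=u_{x-1}+u_{x+1}$. The $V_x$ are i.i.d. with a bounded density supported in $[0,1]$, and for some $c,q>0$
$$\mathbb P(V_0>1-s)\ge cs^q\qquad(0<s<1).\tag{1.2}$$
The uniform distribution is an example. The mass $\|u\|^2=\sum|u_x|^2$ is conserved, and $\ell^2$ solutions are global. A solution is *localized* if
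$$\lim_{R\to\infty}\ \sup_{t\ge0}\sum_{|x|>R}|u_x(t)|^2=0.\tag{1.3}$$

For $\delta=0$, almost surely every solution is localized. Bourgain and Wang [BW] singled out the validity of (1.3) for $\delta\neq0$ as a central question, and verified it for a family of small quasi-periodic solutions. We show that in general the answer is negative.

*Earlier work.*

The rigorous literature is on the side of localization. Invariant tori were constructed in [FSW] for a related model, in [BW] at large disorder, and in [LW] at any disorder in one dimension. Localization for long finite times is proved in [WZ, CSZ]. For related anharmonic chains, slow decorrelation and slow decay of the maximum are proved in [DHP, DGHH]. Simulations show spreading [PS], and Basko [Ba] has given a physical argument attributing it to Arnold diffusion. See [FKS] for a survey.

The closest rigorous instability results are those of Kaloshin, Levi and Saprykina [KLS] and of Giuliani and Guardia [GG]. They transport energy along lattices of pendulums, with couplings designed for that purpose. In (1.1) there is no such freedom. To our knowledge, no solution violating (1.3) was known.

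*Statement of the Theorem.*

**Theorem.** *There is $\epsilon_0>0$ such that for each $0<\epsilon<\epsilon_0$ there are $p_0$ and $\kappa>0$ with the following property. For almost every $V$, every $p\ge p_0$ and every $\delta>0$, equation (1.1) has a solution $u\ne0$ such that*

*(i) $u(0)$ is supported on four consecutive sites, and $\delta^{1/p}\|u(0)\|^2\le3$;*

*(ii) along a sequence of times $t_j\to\infty$,*
$$\sum_{x\,\ge\,\log t_j/(10|\log\epsilon|)}|u_x(t_j)|^2\ \ge\ \kappa\|u(0)\|^2 .$$

**Corollary.** *This solution is not localized. Its orbit is not precompact in $\ell^2$, so it is not almost periodic. For every $s>0$,*
$$\limsup_{t\to\infty}\ (\log t)^{-s}\sum_x|x|^s|u_x(t)|^2>0 .$$

*Comments.*

Unbounded moments alone could be produced by vanishing amounts of mass. In the Theorem a fixed fraction of the mass goes arbitrarily far.

The power $p$ must be large in terms of $\epsilon$, and the cubic equation is not covered. The initial datum is special: it depends on $V$, as does its position, and it is strongly nonlinear on two sites. The mass comes back between the times $t_j$. We make no claim about typical data or about $\mathbb Z^d$, $d\ge2$.

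*A sketch of the construction.*

Two sites of large amplitude form a pendulum with two homoclinic loops. By selecting the sequence of loops, which is encoded in the initial datum, we can give the two half-lines a prescribed impulse at each unit of time. The impulses come from a finite alphabet and carry small errors (section 2). Steering slow variables through a chaotic fast system is an idea of Gelfreich and Turaev [GT]; see also [BG].

The main difficulty is that these impulses heat infinitely many localized modes, and the construction must last forever. In section 3 we select them so that the accumulated error has cancellation at every frequency and on every time interval. This allows the impulses to imitate any small, rapidly decaying force. We use this to cancel the nonlinearity on the half-lines and to simulate a damping (section 4).

The mass is sent to rare wells near the top of the spectrum. Their ground states are so flat that they can hold a fixed mass and remain weakly nonlinear (section 5). We fill and empty these wells one after another (sections 6 and 7).

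*Notation.*

By scaling we take $\delta=1$, and we write $N(u)=|u|^{2p}u$. From now on $\delta_x$ is the unit vector at $x$. We fix
$$\eta=10^{-4},\qquad\gamma=10^{-7},\qquad K=10^6 .$$
The parameter $\epsilon$ is small in terms of absolute constants and of the law of $V_0$. For sequences on $\mathbb N=\{1,2,\dots\}$ put
$$\|\xi\|_*=\sum_x\epsilon^{-(1+\gamma)(x-1)}|\xi_x| ,$$
and for pairs of sequences add the two norms. On a half-line, $\epsilon\Delta+V$ has norm at most $2+\epsilon^{-\gamma}$ with respect to $\|\cdot\|_*$.

## 2. Four sites acting as a control

We set apart the sites $-1,0,1,2$. Write $z=(u_{-1},u_2)\in\mathbb C^2$, and describe the two half-lines by $Z=(Z^1,Z^2)$, where $Z^1_x=u_{-1-x}$ and $Z^2_x=u_{2+x}$. Let $H$ be the direct sum of the two half-line operators. Then
$$i\partial_tZ=HZ+N(Z)+\epsilon z\delta_1 .\tag{2.1}$$
Let $S_t$ be the flow of (2.1) with $z=0$. Our alphabet is
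$$\mathcal A=\{(\pm1,0),(\pm i,0),(0,\pm1),(0,\pm i)\}.$$

**Proposition 2.1.** *Let $0<\sigma<1/2$. There are $b\in(0,\sigma^2)$ and $p_1$, depending only on $\epsilon$ and $\sigma$, such that the following holds for $p\ge p_1$ and every $V\in[0,1]^{\mathbb Z}$.*

*Assign the state $Z_0=0$ to the empty word. Whenever a word $a_0\dots a_{m-1}$ has a state $Z_m$ with $\|Z_m\|\le b/\sigma$, each extension $a_0\dots a_m$ can be assigned a state $Z_{m+1}$ with*
$$\|Z_{m+1}-S_1Z_m-b\,a_m\delta_1\|_*\le\sigma b .\tag{2.2}$$
*The assignment has the following property. If $\|Z_m\|\le b/\sigma$ for all $m$ along an infinite word, then (1.1) has a solution with $u(0)$ supported in $\{-1,0,1,2\}$, $\|u(0)\|^2\le3$, and $\|Z(m)-Z_m\|_*\le b$ for all $m$.*

**Proof.** We choose $\vartheta$, $\beta$, $1/p$ in this order, each small in terms of $\epsilon$, $\sigma$ and the preceding ones, with $1/\vartheta$ an even integer. Put
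$$\rho=\vartheta^{3/2},\qquad d=\rho^2,\qquad b=\epsilon\beta\vartheta .$$
Constants in $O$ depend only on $\epsilon$, and those in $O'$ also on $\vartheta$. The symbol $o(1)$ refers to $p\to\infty$.

*Step 1: the limit $p\to\infty$.* Write
$$(u_0,u_1)=(\sqrt{I_1}e^{-i\theta_1},\sqrt{I_2}e^{-i\theta_2}),\qquad I_j^p=p\epsilon\,e^{r_j},\qquad\mathbf u=(e^{-i\theta_1},e^{-i\theta_2}).$$
In this proof a dot is the derivative in $\tau=p\epsilon t$. For bounded $r_j$ we have $I_j=1+O(p^{-1}\log p)$. Up to errors of this order in $C^1$, equation (1.1) gives $\dot\theta_j=\partial_{r_j}h$ and $\dot r_j=-\partial_{\theta_j}h$, where
$$h=e^{r_1}+e^{r_2}+2\cos(\theta_1-\theta_2)+2\operatorname{Re}(\bar z\cdot\mathbf u).$$
We work in the region
$$|h-4|\le\beta,\qquad\beta/2\le|z|\le2\beta,\qquad\|Z\|\le\beta .\tag{2.3}$$
There $\dot z=-\frac ip(\mathbf u+O(\beta)+o(1))$, which we write as
$$\frac d{d\tau}\Big(z-\frac{\mathbf u}p\Big)=-\frac1p\big(\dot{\mathbf u}+i\mathbf u+O(\beta)+o(1)\big).\tag{2.4}$$

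The conserved energy of (1.1) equals $\epsilon h+V_0+V_1+O(\beta^2)+o(1)$. The conserved mass equals $2+|z|^2+\|Z\|^2+o(1)$. We shall start from $h=4$, $|z|=\beta$, $Z=0$. Hence, as long as (2.3) holds,
$$h=4+O(\beta^2)+o(1),\qquad|z|^2+\|Z\|^2=\beta^2+o(1).\tag{2.5}$$

*Step 2: the frozen system.* For $z=0$, the flow of $h$ conserves $\Omega=e^{(r_1+r_2)/2}$. The level $h=4$ contains the periodic orbit $r=0$, $\theta_1=\theta_2=\tau$, with multipliers $e^{\pm4\pi}$. Substitution shows that it has the homoclinic orbits
$$\mathbf u=e^{-i\varphi-i\tau}\Big(F(\tau),F\big(\tau+\tfrac{i\pi}2\big)\Big),\qquad F=\frac{\cosh2\tau-i\sinh2\tau}{1+i\sqrt2\sinh2\tau},$$
on which $e^{r_1}=e^{-r_2}=(\sqrt2\cosh2\tau+1)/(\sqrt2\cosh2\tau-1)$.

The function $F$ has period $i\pi$ and one pole per period, at $i\pi/8$, with residue $-i/\sqrt2$. Shifting the contour by $i\pi$ gives
$$\int_{\mathbb R}(\dot{\mathbf u}+i\mathbf u)\,d\tau=ie^{-i\varphi}k,\qquad k=-\frac{\sqrt2\,\pi e^{\pi/8}}{e^\pi-1}\,(1,e^{\pi/2}).\tag{2.6}$$
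Exchanging the two sites gives a second loop, with $k'=(k_2,k_1)$. The real vectors $k,k'$ are neither parallel nor orthogonal. What follows applies to both loops.

Freeze $(h,z)$ in (2.3), and let $f$ be the return map to $\Sigma=\{\theta_1=0\}$. It is analytic and area preserving. By Moser's normal form [Mo], in analytic coordinates near its saddle, depending analytically on $(h,z)$,
$$f(\xi,\zeta)=\big(\Lambda(\xi\zeta)\xi,\ \Lambda(\xi\zeta)^{-1}\zeta\big),\qquad\Lambda(0)=e^{4\pi}+O(\beta).$$

The function $G=h-2\operatorname{Re}(\bar z\cdot\mathbf u)-2\Omega-2$ is an integral of the flow with $z=0$. It vanishes on the loops, and its differential vanishes on the periodic orbit. For general $z$,
$$\dot G=-2\operatorname{Re}\big(\bar z\cdot(\dot{\mathbf u}+i\Omega\mathbf u)\big).$$
By Melnikov's formula [GH, §4.5], the splitting of the separatrices, measured by $G$, is the integral of $\dot G$ along the unperturbed loop, up to a second order error in $C^1(\varphi)$. By (2.6) it equals
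$$2\operatorname{Im}\big(e^{-i\varphi}\,\overline{k\cdot z}\big)+O'(\beta^2).\tag{2.7}$$
If $|k\cdot z|\ge\rho\beta$, there is thus a transverse homoclinic orbit with $e^{-i\varphi}=k\cdot z/|k\cdot z|+O'(\beta)$. The derivative of (2.7) there has modulus at least $\rho\beta$.

*Step 3: curves.* During the time interval $[m,m+1]$ we use the slow variables
$$\mathbf s=(h,z,t,\tilde Z),\qquad\tilde Z=S_{m+1-t}Z(t),$$
with $\tilde Z$ measured in $\|\cdot\|_*$. Since $\|Z\|\le1/2$, we have $DS_t=e^{-itH}+o(1)$ in this norm, and
$$\partial_t\tilde Z=DS_{m+1-t}(Z)(-i\epsilon z\delta_1).\tag{2.8}$$
The right side and its first derivatives in $\mathbf s$ are bounded in $\|\cdot\|_*$, uniformly in (2.3). So the true return map is $(\xi,\zeta,\mathbf s)\mapsto(f(\xi,\zeta),\mathbf s)$, up to $O(p^{-1}\log p)$ in $C^1$.

An *admissible curve* is a $C^1$ graph $(\zeta(\xi),\mathbf s(\xi))$ in $\Sigma$ over $|\xi|\le\beta^3$, with
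$$|\zeta|\le d,\qquad|\zeta'|\le\beta^{-3/2},\qquad\|\mathbf s'\|\le p^{-1/2}.$$
We claim that an admissible curve has subarcs which are mapped onto admissible curves in each of the following ways.

(W) *Waiting*: one return near the saddle.

(E) *Excursion*: if $|k\cdot z|\ge\rho\beta$, a passage of $O'(|\log\beta|)$ returns along the loop, during which $z$ changes by
$$-\frac ip\,k\,\frac{k\cdot z}{|k\cdot z|}+O(d/p).\tag{2.9}$$

Consider first the frozen map. Then (W) is clear from the normal form. For (E), let $\mathcal J$ be the segment $d\Lambda(0)^{-3}\le|\xi|\le d$ of the unstable axis, on the side of the loop. Iterate until the curve stretches over $\mathcal J$, which takes $O'(|\log\beta|)$ returns. By the normal form, the part over $\mathcal J$ has $\zeta=O'(\beta^3)$ and slope $O'(\beta^4)$.

A further $O'(1)$ returns bring this part to $|\zeta|\le d/2$. By (2.7), near the homoclinic point the new $\xi$ has derivative at least $c(\vartheta)\beta$ in modulus, and it covers $[-2\beta^3,2\beta^3]$. The new slope is $O'(1/\beta)$.

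In both cases the conditions on $\zeta$ hold with room to spare, and $\xi$ is expanded by a factor of at least $4$. So for large $p$ they also hold for the true map. Moreover, the new value of $\|\mathbf s'\|$ is at most half of the old one plus $C(\beta)p^{-1}\log p$.

To get (2.9), integrate (2.4). Near the saddle the integrand is $O(|\xi|+|\zeta|+\beta)$, which contributes $O(d)+O'(\beta|\log\beta|)$. Along the loop we use (2.6). At both ends $\mathbf u=(1,1)+O(d)$. This proves the claim.

In the same way, a run of steps (W) lasting a time $t$ changes $z$ by $O(\beta t)+o(1)$.

*Step 4: steering.* Let $\Pi,\Pi'$ be the orthogonal projections on $k,k'$. We can replace $z$ by $e^{-i\psi\Pi}z+O(\rho\beta)$ for any $\psi\in[0,2\pi)$, as follows. If $|k\cdot z|\le2\rho\beta$, do nothing. Otherwise repeat (E) until $\arg(k\cdot z)$ has decreased by $\psi$. By (2.9) this takes $O(p\beta)$ excursions. During them $|k\cdot z|$ and the component of $z$ orthogonal to $k$ change by $O(d\beta)$, so (E) remains available. The same holds for $\Pi'$.

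The matrices $i\Pi,i\Pi'$ generate the Lie algebra of $U(2)$. By Chow's theorem and compactness, every element of $U(2)$ is a product of a bounded number of the above rotations. So we can bring $z$ within $O(\rho\beta)$ of any point of the same norm, in a time $t=O'(\beta|\log\beta|)$.

Given $a_m$, divide $[m,m+1]$ into $\vartheta^{-2}$ equal parts. Let $a(t)=a_m$ on the last $\vartheta^{-1}$ parts, and let $a(t)$ alternate between $a_m$ and $-a_m$ on the others. At the start of each part, steer $z$ towards $i|z|a(t)$. Then use (W) until the end of the part.

By induction over the parts, the integral of (2.8) stays $O(b)$. Hence $\|Z\|=O(b/\sigma)$, and (2.5) gives $|z|=\beta(1+O(\rho))$. In particular (2.3) persists, and $z=i\beta a(t)+O(\rho\beta)$ outside a set of times of measure at most $\rho$. The total change of $\tilde Z$ is therefore
$$\epsilon\beta\int_m^{m+1}e^{-i(m+1-t)H}a(t)\delta_1\,dt+O(\rho\beta)=b\,a_m\delta_1+O(\vartheta^{1/2}b).$$

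Let $Z_{m+1}$ be the value of $\tilde Z$ at the midpoint of the last curve. Along each curve $\mathbf s$ varies by $o(1)$, so (2.2) follows. Passing to the next unit interval multiplies $\|\mathbf s'\|$ by $O(1)$. This is harmless, because the last run of steps (W) has reduced it to $o(p^{-1/2})$.

Start from the curve $\zeta=0$, $h=4$, $z=(\beta,0)$, $t=0$, $Z=0$. An infinite word determines nested compact subarcs of it. A common point of these arcs is the required initial datum. $\square$

## 3. Choice of the controls

The next lemma is a vector balancing statement in the spirit of Beck [Be]. Its new feature is that the errors may depend arbitrarily on the choices already made, including the current one.

**Lemma 3.1.** *There are absolute constants $\sigma_0,C_*$ with the following property. Suppose that to each finite word $a_0\dots a_m$ is attached a function $e_m:\mathbb R/2\pi\mathbb Z\to\mathbb C^2$ with $\|e_m\|_{C^4}\le\sigma_0$. Then there is an infinite word such that, for all $\mu$ and all intervals $J$ of indices,*
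$$\Big|\sum_{m\in J}e^{i\mu m}\big(a_m+e_m(\mu)\big)\Big|\le C_*|J|^{39/40}.\tag{3.1}$$

**Proof.** Write $e^{i\mu m}(a_m+e_m(\mu))=\sum_no_m(n)e^{i\mu n}$. If $\sigma_0$ is small,
$$|o_m(n)-a_m1_{n=m}|\le\tfrac1{10}(1+|n-m|)^{-4}.$$
For an interval $I$ put
$$o_I=\sum_{m\in I}o_m,\qquad\hat o_I(\mu)=\sum_no_I(n)e^{i\mu n},\qquad W_I(n)=\sum_{m\in I}(1+|n-m|)^{-4}\le2 .$$
For $\ell\in\ell^\infty(\mathbb Z;\mathbb C^2)$ put $\langle\ell,o\rangle=\operatorname{Re}\sum_n\overline{\ell(n)}\cdot o(n)$.

Let $T_0$ be a large integer, $T_{k+1}=T_k^4$ and $r_k=T_k^{-1/10}$. A *$k$-block* is an interval of length between $T_k$ and $3T_k$. Every choice of letters on a $0$-block is called *good*. A choice on a $(k+1)$-block $I$ is good if $I$ splits into $k$-blocks with good choices, and $\sup_\mu|\hat o_I(\mu)|\le5r_{k+1}|I|$.

*Claim.* There are constants $c_k\le1$ such that, for every $k$-block $I$, every word preceding it and every $\ell$, some good choice on $I$ satisfies
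$$\langle\ell,o_I\rangle\ge r_k\sum_{n\in I}|\ell(n)|-c_k\sum_{n\notin I}W_I(n)|\ell(n)| .\tag{3.2}$$

For $k=0$, take $c_0=1/10$ and choose $a_m$ with $\operatorname{Re}\overline{\ell(m)}\cdot a_m\ge|\ell(m)|/2$.

Assume the claim for $k$. We apply the Hahn–Banach theorem in $\ell^1$ to the sum of two compact convex sets. The first is the convex hull of the good $o_I$. The second consists of the sequences vanishing on $I$ and bounded by $c_kW_I$. By (3.2), the sum contains every $v$ supported in $I$ with $|v(n)|\le r_k$. So for each such $v$ there is a probability distribution on good choices with
$$\mathbb E\,o_I=v\ \text{ on }I,\qquad|\mathbb E\,o_I|\le c_kW_I\ \text{ outside }I.\tag{3.3}$$

Now let $I$ be a $(k+1)$-block and let $\ell$ be given. Cut $I$ along a progression of step $T_k$, omitting the cuts within $T_k$ of its ends. This gives $k$-blocks $I_j$. For $n\in I$,
$$\sum_{j:\,n\notin I_j}W_{I_j}(n)\le C\sum_{\text{cuts }t}(1+|n-t|)^{-3}.$$
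Averaging over the offset of the progression, we can arrange that
$$\sum_j\sum_{n\in I\setminus I_j}W_{I_j}(n)|\ell(n)|\le\frac C{T_k}\sum_{n\in I}|\ell(n)| .$$

Let $v=2r_{k+1}\ell/|\ell|$, with $v=0$ where $\ell=0$. Choose the letters on the $I_j$ successively at random, using (3.3) for $v|_{I_j}$ conditionally on the past. Since $\sum_jW_{I_j}=W_I$,
$$\mathbb E\langle\ell,o_I\rangle\ge\Big(2r_{k+1}-\frac C{T_k}\Big)\sum_{I}|\ell|-c_k\sum_{I^c}W_I|\ell| .$$

For fixed $\mu$, the variable $\hat o_{I_j}(\mu)$ is $O(T_k)$, and its conditional mean is at most $2r_{k+1}|I_j|+C$ in modulus. Note that $1/T_k=T_{k+1}^{-1/4}\ll r_{k+1}$. Apply Azuma's inequality on a net of $O(T_{k+1}^2)$ values of $\mu$. It shows that the choice on $I$ fails to be good with probability at most $\pi_k=\exp(-T_{k+1}^{1/2})$.

We always have $|\langle\ell,o_I\rangle|\le2\sum_I|\ell|+\sum_{I^c}W_I|\ell|$. Conditioning on a good choice therefore gives (3.2) for $k+1$, with $c_{k+1}=c_k+2\pi_k$. This proves the claim.

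Take a good word on $[0,T_k)$, and decompose an interval $J$ into maximal blocks and $O(1)$ remaining points. The $j$-blocks that occur have $T_j\le|J|$, and their total length is at most $\min(|J|,6T_{j+1})$. Since $r_j=T_{j+1}^{-1/40}$, summing over $j$ gives (3.1). Letting $k\to\infty$ and using compactness, we obtain an infinite word. $\square$

## 4. Response of a damped half-line

Here $H=\epsilon\Delta+V$ acts on one half-line, and $H_X$ is its restriction to $[1,X]$. For a large integer $x_0$ put
$$\nu_x=\epsilon^{\eta(x+x_0)},\qquad A=H-i\nu,\qquad\tau_x=\nu_x^{-1.02}.$$
Let $\Gamma_\tau$ be the boundary of the rectangle $|\operatorname{Re}\mu|\le2$, $-2\le\operatorname{Im}\mu\le1/\tau$. We assume the following bounds for all $x,y,X$, all $t\ge0$ and $\tau=1,2,4,\dots$:
$$\begin{aligned}|e^{-itA}(x,y)|&\le C_0(1+t)^\gamma(x+y)^4\epsilon^{(1-\gamma)|x-y|},\\ \int_{\Gamma_\tau}|(A-\mu)^{-1}(y,1)|\,|d\mu|&\le C_0\tau^\gamma y^4\epsilon^{(1-\gamma)y},\\ |e^{\pm itH_X}(x,y)|&\le C_0(1+t)^\gamma X^4\epsilon^{(1-\gamma)|x-y|}.\end{aligned}\tag{L}$$
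They are proved in the Appendix. In this section $C$ depends only on $\epsilon$ and $C_0$, while $C_1$ may also depend on $x_0$.

**Lemma 4.1.** *Let $|\psi_x|\le\epsilon^{\theta x}$ with $0.995\le\theta\le1-2\gamma$. Then*
$$|(e^{-itA}\psi)_y|\le C(1+t)^\gamma y^4\epsilon^{\theta y}.\tag{4.1}$$
*For $t\ge\tau_0$ we have $\|e^{-itA}\psi\|\le\mathcal D(t):=C\epsilon^{-x_0}t^{-9840}$. Moreover $\int_{\tau_y}^\infty\mathcal D\le C\epsilon^y$.*

**Proof.** The bound (4.1) follows from (L). Put $\psi(t)=e^{-itA}\psi$. For every $X\ge0$,
$$\partial_t\|\psi(t)\|^2\le-2\nu_X\big(\|\psi(t)\|^2-\|1_{x>X}\psi(t)\|^2\big).$$
Hence $\|\psi(t)\|\le Ce^{-\nu_Xt}+Ct^\gamma(1+X)^4\epsilon^{\theta X}$. Take the largest $X$ with $\nu_X\ge t^{-0.99}$. Then $X\le C\log t$ and $\epsilon^{\theta X}\le C\epsilon^{-x_0}t^{-9850}$, which gives the second bound. The last one holds because $1.02\cdot9839\,\eta>1$. $\square$

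Define polynomials by $P_0=0$, $P_1=1$ and
$$\epsilon P_{x+1}=(\mu-V_x+i\nu_x)P_x-\epsilon P_{x-1}.$$
Then $\delta_x=P_x(A)\delta_1$, and $|P_x(\mu)|\le(8/\epsilon)^{x-1}$ for $|\mu|\le5$. So
$$\hat\xi(\mu)=\sum_xP_x(\mu)\xi_x$$
is analytic and bounded by $\|\xi\|_*$ on this disc, and $\xi=\hat\xi(A)\delta_1$.

For real $|\mu|\le5/2$ we also have
$$\xi=\hat\xi(\mu)\delta_1+(A-\mu)\xi^\mu,\qquad|\xi^\mu_y|\le\sum_{x>y}(8/\epsilon)^{x-y}|\xi_x|\le C\epsilon^{(1+\gamma)y}\|\xi\|_* .\tag{4.2}$$
For $\xi=\delta_x$, this is obtained by solving for $\xi^\mu_{x-1},\xi^\mu_{x-2},\dots$ in turn. The coefficient of $\delta_1$ is found by pairing with $(P_y(\mu))_y$.

Call a sequence $\Xi_0,\Xi_1,\dots$ *balanced* if $\|\Xi_m\|_*\le2b$ and
$$\Big|\sum_{m\in J}e^{i\mu m}\hat\Xi_m(\mu)\Big|\le C_*b|J|^{39/40}$$
for all intervals $J$ and all real $|\mu|\le5/2$. A finite balanced sequence stays balanced when extended by zeros. Put
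$$w(t)=\sum_{m+1\le t}e^{-i(t-m-1)A}\,\Xi_m .\tag{4.3}$$

**Lemma 4.2.** *If $(\Xi_m)$ is balanced, then*
$$|w_y(t)|\le Cb\,\nu_y^{-0.995}y^4\epsilon^{(1-\gamma)y}.\tag{4.4}$$
*Consequently*
$$|w_y|\le C_1b\,\epsilon^{(1-2\eta)y},\qquad\|\nu w\|_*\le Cb\,\epsilon^{5\gamma x_0}.\tag{4.5}$$
*For real $|\mu|\le5/2$ and time intervals $J$ of length at most $T$, where $T\ge1$,*
$$\Big|\int_Je^{i\mu t}w_y\,dt\Big|\le C_1b\big(T^{39/40}\epsilon^{(1-4\eta)y}+T\epsilon^{(1+\gamma)y}\big).\tag{4.6}$$
*The bounds (4.4) and (4.5) also hold for $\tilde w(t)=-i\int_0^te^{-i(t-s)A}\Upsilon(s)\,ds$, provided that*
$$\sup_t|\Upsilon_x|+\int|\Upsilon_x|\,dt\le b\,\epsilon^{(1-\eta/10)x}\quad\text{for all }x.\tag{4.7}$$

**Proof.** Take a dyadic $\tau\in[\tau_y,2\tau_y]$. By Lemma 4.1, the terms of (4.3) with $t-m-1>\tau$ contribute at most $Cb\epsilon^y$ at the site $y$. The other terms sum to
$$\frac1{2\pi i}\oint_{\Gamma_\tau}(\mu-A)^{-1}(y,1)\sum_me^{-i\mu(t-m-1)}\hat\Xi_m(\mu)\,d\mu .$$
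Replacing $\hat\Xi_m(\mu)$ by $\hat\Xi_m(\operatorname{Re}\mu)$ changes the inner sum by at most
$$Cb|\operatorname{Im}\mu|\sum_me^{(t-m-1)\operatorname{Im}\mu}\le Cb .$$
Summation by parts then bounds the inner sum by $Cb\tau^{39/40}$. Now (L) gives (4.4), because $1.02\,(39/40+\gamma)<0.995$. The bounds (4.5) follow, since $0.005\,\eta=5\gamma$.

For $\tilde w$, use (L) when $t-s\le\tau_y$ and Lemma 4.1 when $t-s>\tau_y$. The result is at most $Cb\,\tau_y^\gamma y^4\epsilon^{(1-\eta/10)y}$, which implies (4.4).

For (4.6), let $W=\int_Je^{i\mu t}w\,dt$ and $\xi=\sum_{m+1\in J}e^{i\mu(m+1)}\Xi_m$. Integrating the equation of $w$ and using (4.2) gives
$$(\mu-A)(iW-\xi^\mu)=\psi,\qquad\psi:=\big[e^{i\mu t}w\big]_{\partial J}-\hat\xi(\mu)\delta_1 .$$
Here $|\psi_x|\le C_1bT^{39/40}\epsilon^{(1-2\eta)x}$. By Lemma 4.1,
$$iW-\xi^\mu=-i\int_0^\infty e^{is(\mu-A)}\psi\,ds .$$
Splitting this integral at $s=\tau_y$ bounds its $y$-th entry by the first term of (4.6). By (4.2), $\xi^\mu_y$ is bounded by the second. $\square$

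## 5. Extremal wells and standing waves

Let $E_+=1+2\epsilon$ be the top of the spectrum. A pair of integers $(X,R)$ is an *$s$-well* if the following conditions hold:

- $KR/2\le X\le KR$ and $R\ge s^{-3}$;
- the largest eigenvalue $\mu_0$ of $H_X$ is at least $E_+-s$, and all the others are at most $\mu_0-s^3$;
- its normalized eigenfunction $\phi$ satisfies $|\phi_R|\ge1/R$.

**Lemma 5.1.** *With probability at least $10^{-15}$, there are $s$-wells with arbitrarily small $s$.*

**Proof.** Let $\lambda(I)\ge\lambda_2(I)$ be the two largest eigenvalues of the restriction of $H$ to an interval $I$. We first note a Minami-type bound:
$$\mathbb P(\lambda_2[1,X]>E)\le\mathbb P(\lambda[1,X]>E)^2.\tag{5.1}$$
Indeed, let $x$ be the first site with $\lambda[1,x]>E$. Delete this site. By interlacing, $\lambda_2[1,X]>E$ forces $\lambda[x+1,X]>E$. Since $x$ is a stopping time, (5.1) follows.

Let $s$ be small, $\ell=\lceil s^{-2}\rceil$ and $\pi(E)=\mathbb P(\lambda[1,2\ell]>E)$. By (1.2), a run of $Cs^{-1/2}$ sites with $V_x>1-s/4$ shows that
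$$\pi(E_+-s/2)\ge e^{-1/s}.$$
The Lifshitz tail theorem [Si] implies that the density of states gives mass at most $\exp(-s^{-1/3})$ to $[E_+-s,E_+]$. By interlacing,
$$\pi(E_+-s)\le(2\ell+1)\exp(-s^{-1/3}).$$
Divide $[E_+-s,E_+-s/2]$ into steps of length $3s^3$. By the lower bound, one of them satisfies $\pi(E+3s^3)\ge\pi(E)/2$.

Put $\theta=10^{-2}K^{-2}$, $X_0=2\ell\lfloor\theta/\pi(E)\rfloor$ and $X=KX_0$. By the upper bound, $X_0\ge s^{-3}$. Using independent intervals of length $2\ell$,
$$\mathbb P\big(\lambda[X_0+1,2X_0]>E+3s^3\big)\ge\theta/5 .$$
Cover $[1,X]$ by at most $X/\ell+2$ overlapping intervals $I_j$ of length $2\ell$. The IMS localization formula gives $\lambda[1,X]\le\max_j\lambda(I_j)+C\ell^{-2}$. Hence $\mathbb P(\lambda[1,X]>E+s^3)\le3K\theta$. By (5.1), with probability at least $\theta/5-9K^2\theta^2\ge10^{-15}$,
$$\lambda[X_0+1,2X_0]>E+3s^3\quad\text{and}\quad\lambda_2[1,X]\le E+s^3 .$$

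On this event, the top eigenfunction of $[X_0+1,2X_0]$ has squared overlap at least $s^3$ with $\phi$. So $\phi_R^2\ge s^3/X_0\ge R^{-2}$ for some $R\in(X_0,2X_0]$, and $(X,R)$ is an $s$-well. Take a sequence $s\to0$ and apply Fatou's lemma. $\square$

From now on $L$ denotes any quantity bounded by $\exp(C\log^2R)$, where $C$ may depend on all parameters except the well.

**Lemma 5.2.** *Assume (L) and $p\ge20$. Let $(X,R)$ be an $s$-well with $s$ small enough. For $0\le\alpha\le1$ there are real $\Phi_\alpha$ and $\omega_\alpha$ with*
$$H_X\Phi_\alpha+\Phi_\alpha^{2p+1}=\omega_\alpha\Phi_\alpha .$$
*They satisfy*
$$\alpha\le\|\Phi_\alpha\|\le2\alpha,\quad(2p+1)\|\Phi_\alpha\|_\infty^{2p}\le\tfrac{s^3}{10},\quad|\omega_\alpha-\mu_0|\le\tfrac{s^3}{10},\quad|\partial_\alpha\omega_\alpha|\le1,$$
$$|\Phi_\alpha(x)|+|\partial_\alpha\Phi_\alpha(x)|\le L\epsilon^{(1-2\gamma)|x-R|}.\tag{5.2}$$
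*The real-linear operator*
$$\mathcal Ld=-i\big[(H_X-\omega_\alpha)d+\Phi_\alpha^{2p}\big((p+1)d+p\bar d\big)\big]$$
*satisfies $\|e^{t\mathcal L}\|\le L(1+|t|)$. In particular its spectrum is imaginary.*

**Proof.** We have $\epsilon\|\nabla\phi\|^2\le E_+-\mu_0\le s$, so $\|\phi\|_\infty\le Cs^{1/4}$. Let $\mathcal G$ be $(\omega-H_X)^{-1}$ on $\phi^\perp$ and $0$ on $\phi$. With $\Phi=\alpha(\phi+\psi)$ and $\psi\perp\phi$, the equation becomes
$$\psi=\alpha^{2p}\mathcal G(\phi+\psi)^{2p+1},\qquad\omega=\mu_0+\alpha^{2p}\langle\phi,(\phi+\psi)^{2p+1}\rangle .$$
On the set $\|\psi\|\le s^{1/4}$, $|\omega-\mu_0|\le s^3/10$, the nonlinearity and its derivative are $O(s^{p/2})$, while $\|\mathcal G\|\le2s^{-3}$. So the right side is a contraction of this set. This gives $\Phi_\alpha$, $\omega_\alpha$, the first line of bounds, and $\|\partial_\alpha\Phi_\alpha\|\le2$.

The projection on $\phi$ and the operators $\mathcal G,\mathcal G^2$ are functions of $H_X$ that are smooth at the scale $s^3\ge1/R$. By (L) and Fourier inversion, their kernels are at most $R^C\epsilon^{(1-\gamma)|x-y|}$. Since $|\phi_R|\ge1/R$, we get $|\phi_x|\le R^C\epsilon^{(1-\gamma)|x-R|}$.

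Now use $\Phi=\alpha\phi+\mathcal G\Phi^{2p+1}$. Let $n(l)$ be the norm of $\Phi$ on $|x-R|>l$. Split the source at distance $l$ from $R$. Apply the kernel bound to the inner part and the operator bound to the outer part. For any $C'$, this gives
$$n(l+C''\log R)\le R^{-C'}+\tfrac12n(l),$$
with $C''$ depending on $C'$. Thus $|\Phi(x)|\le3R^{-C'}$ for $|x-R|\ge C\log^2R$.

Let $M=\max_x|\Phi(x)|\epsilon^{-(1-2\gamma)|x-R|}$. For large $C'$, the kernel bound now gives $M\le L+M/2$. This proves (5.2) for $\Phi$. The bound for $\partial_\alpha\Phi$ follows from
$$\partial_\alpha\Phi=\phi+(2p+1)\mathcal G\,\Phi^{2p}\partial_\alpha\Phi-(\partial_\alpha\omega)\,\mathcal G^2\Phi^{2p+1}.$$

Finally, write $d=d_1+id_2$, $\mathcal L_-=H_X-\omega+\Phi^{2p}$ and $\mathcal L_+=\mathcal L_-+2p\Phi^{2p}$. The linear flow is
$$\partial_td_1=\mathcal L_-d_2,\qquad\partial_td_2=-\mathcal L_+d_1 .$$
The vector $e=\phi+\psi$ satisfies $\mathcal L_-e=0$, and both $\mathcal L_\pm$ are at most $-s^3/2$ as forms on $e^\perp$. The flow conserves $\langle e,d_1\rangle$ and $\langle d_1,\mathcal L_+d_1\rangle+\langle d_2,\mathcal L_-d_2\rangle$. These bound $d_1$ and the $e^\perp$-component of $d_2$ by $Cs^{-3}\|d(0)\|$. The remaining component grows at most linearly. $\square$

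## 6. Filling and emptying a well

Fix a well $(X,R)$ as in Lemma 5.2. The *stage* attached to it is the time interval $[t_0,t_{2n+2}]$, where
$$T=\lceil\epsilon^{-R/20}\rceil,\qquad n=\lceil\epsilon^{-2R}\rceil,\qquad t_k=\lceil\epsilon^{-R}\rceil+kT .$$
For $0\le k\le2n$ put
$$\alpha_k=b\Big(1-\frac{|k-n|}n\Big),\qquad U_k(t)=e^{-i\theta_k(t)}\Phi_{\alpha_k}.$$
Here $\theta_k$ is affine with slope $\omega_{\alpha_k}$, and $\theta_k(t_k)=\theta_{k-1}(t_k)$. Let $B_k(t)$ be the derivative of $N$ at $U_k(t)$.

Let $U=U_k$ and $B=B_k$ on $[t_k,t_{k+1})$, and let both vanish at other times. Thus the mass of $U$ rises from $0$ to at least $b^2$ and returns to $0$.

The jumps of $U$, and the scattering of $w$ by $U$, create a deviation. The next lemma removes it by a very small force at the site $1$. The proof combines two standard devices of control theory, notch filters and flatness [FLMR].

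**Lemma 6.1.** *Let $1\le k\le2n$. There are functions $D_k(t)$ on $[1,X]$ and scalars $v_k(t)$, vanishing for $t\notin[t_k,t_{k+2})$, such that*
$$i\partial_tD_k=H_XD_k+B_kD_k+1_{[t_k,t_{k+1})}B_kw+v_k\delta_1,\qquad D_k(t_k)=U(t_k-)-U(t_k).$$
*Their values at time $t$ depend only on $w$ up to time $t$. If $w$ comes from a balanced sequence and $R$ is large, then*
$$|v_k|\le\epsilon^{\gamma R/2},\qquad|D_k(x)|\le\epsilon^{0.8R+(1-2\gamma)|x-R|}+\epsilon^{x+\gamma R/2}.\tag{6.1}$$

**Proof.** In this proof $C$ is an absolute constant. For $d=e^{i\theta_k}D_k$ and $v=e^{i\theta_k}v_k$, the equation reads
$$\partial_td=\mathcal Ld+F_0-iv\delta_1 .$$
The source $F_0$ is the sum of $-ie^{i\theta_k}1_{[t_k,t_{k+1})}B_kw$ and of the point mass $\Phi_{\alpha_{k-1}}-\Phi_{\alpha_k}$ at time $t_k$. We regard $d$ and $F_0$ as $\mathbb R^{2X}$-valued.

*The filter.* Let $\lambda_1,\dots,\lambda_{2X}$ be the eigenvalues of $\mathcal L$, with multiplicity. They are imaginary, and $|\omega_{\alpha_k}|+|\lambda_j|\le5/2$. Fix $\chi\ge0$ supported in $[0,1]$, with integral $1$ and $|\chi^{(l)}|\le C^{l+1}(l+1)^{2l}$. Put
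$$T'=\frac T{2X},\qquad h_j(t)=\frac{e^{\lambda_jt}}{T'}\chi\Big(\frac t{T'}\Big),\qquad\mathcal B=\prod_j(1-h_j*).$$
The operator $\mathcal B$ is convolution with a real measure on $[0,T]$ of total variation at most $4^X$. The Laplace transform of this measure vanishes at each $\lambda_j$, with multiplicity. By the Cayley–Hamilton theorem, the solution of
$$\partial_td_0=\mathcal Ld_0+\mathcal BF_0,\qquad d_0=0\ \text{ for }t<t_k,$$
therefore vanishes for $t\ge t_{k+2}$.

By (4.5) and (5.2), the total variation of $F_0$ in time, with values in $\ell^2$, is at most $LT\epsilon^{(1-2\eta)R}$. Lemma 5.2 gives
$$\|d_0\|\le4^XLT^2\epsilon^{(1-2\eta)R}\le\epsilon^{0.89R}.$$
Apply Duhamel's formula again, now with $e^{-itH_X}$, and use (L) and $\Phi^{2p}\le L\epsilon^{9|x-R|}$. We get
$$|d_0(x)|\le\epsilon^{0.8R+(1-2\gamma)|x-R|}.$$

*The extra force is small.* Let
$$F=(\mathcal B-1)F_0=-\sum_j\prod_{i<j}(1-h_i*)\,h_j*F_0 .$$
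Estimate $h_j*F_0$ by (4.6) and integration by parts. Since $T'\gg X^2$, all time derivatives of $F_x$ of order at most $X+1$ are bounded by $C^Xf_x$, where
$$f_x=L\epsilon^{9|x-R|}\big(T'^{-1/40}\epsilon^{(1-4\eta)x}+\epsilon^{(1+\gamma)x}\big)+L\epsilon^{2R+(1-2\gamma)|x-R|}.$$
We have $1/800-4\eta>\gamma$ and $2\gamma X\le0.2R$. Therefore
$$\sum_{x\le X}\epsilon^{-x}f_x\le L\epsilon^{\gamma R}.\tag{6.2}$$

*Moving the force to the site $1$.* We solve
$$\partial_tc=\mathcal Lc-F-iv\delta_1,\qquad c_X=0 .$$
The equation at a site $x\ge2$ expresses $c_{x-1}$ through $c_x$, $\partial_tc_x$, $c_{x+1}$ and $F_x$, at the cost of a factor $C/\epsilon$. The equation at the site $1$ defines $v$. Thus $c$ and $v$ are combinations of time derivatives of $F$ of order at most $X$, and
$$|c_y|\le C^X\sum_{x>y}\epsilon^{y-x}f_x,\qquad|v|\le C^X\sum_x\epsilon^{-x}f_x .$$
For small $\epsilon$ we have $C^X\le C^{KR}\le\epsilon^{-\gamma R/4}$. By (6.2), $d=d_0+c$ and $v$ have the required properties. $\square$

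Put $D=\sum_kD_k$ and $v=\sum_kv_k$, where at most two terms are nonzero at any time. The function $U+D$ is continuous in time. Extending it by zero beyond $X$ produces the boundary term
$$\Upsilon=(H-H_X)(U+D)=\epsilon(U+D)_X\,\delta_{X+1}.$$
The stage lasts at most $C\epsilon^{-2.05R}$. So (5.2) and (6.1) give, for large $R$,
$$\sup_t\|\Upsilon\|+\int\|\Upsilon\|\,dt\le\epsilon^{X-4R}.\tag{6.3}$$
Since $\eta X/10\ge5R$, this implies (4.7).

## 7. Proof of the theorem

*Choice of the constants.*

Fix a smooth cutoff $\chi_0$, equal to $1$ on $[-5/2,5/2]$ and supported in $(-3,3)$. By Cauchy's estimates there is an absolute $\sigma_1\le1$ such that, for pairs of sequences,
$$\|\xi\|_*\le\sigma_1\quad\Longrightarrow\quad\|\chi_0\hat\xi\|_{C^4}\le\sigma_0 .$$

Fix a small $\epsilon$. By Lemma A, choose $C_0$ so that, whatever $x_0$ is, (L) fails on a given half-line with probability at most $10^{-16}$. Next choose $x_0$ large. This fixes $C_1$. Then choose $\sigma$ small in terms of $\sigma_1$ and $C_1$, take $b$ from Proposition 2.1, and finally choose $p_0\ge\max(p_1,20)$ large. None of these constants depends on $V$.

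Consider the event that (L) holds on both half-lines and that the right half-line has $s$-wells with $s\to0$. By Lemma 5.1 it has positive probability. By ergodicity, almost every $V$ has a translate in it. So we may assume that $V$ belongs to this event.

Let $p\ge p_0$. Select a sequence of wells with $R$ large and increasing so fast that each stage ends before half of the starting time of the next. Let $U,B,D,v,\Upsilon$ now denote the sums over all stages.

*Decomposition of the state.*

Given a word and its states $Z_m$, we define $\Xi_m$ recursively. The vectors $\Xi_0,\dots,\Xi_{m-1}$ determine $w$ on both half-lines for $t<m+1$, by (4.3). On the right half-line they then determine $D$, $\Upsilon$, and the function $\tilde w$ of Lemma 4.2. Put
$$Y=U+E,\qquad E=w+\tilde w+D,\qquad\Xi_m=Z_{m+1}-Y((m+1)-).$$
On the left half-line $Y=w$. Since $U+D+\tilde w$ is continuous, $Y(m)=Z_m$ for every $m$.

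**Lemma 7.1.** *Suppose that $\Xi_0,\dots,\Xi_{m-1}$ are balanced on both half-lines. Then $\|Z_m\|\le b/\sigma$, and for every letter $a_m$,*
$$\|\Xi_m-b\,a_m\delta_1\|_*\le\sigma_1b .\tag{7.1}$$

**Proof.** By (4.5), (6.1) and (6.3), after enlarging $C_1$,
$$|E_x|\le C_1b\,\epsilon^{0.7x}.\tag{7.2}$$
Also $\|U\|\le2b$. So $\|Y\|\le b/\sigma<1/2$ for $t<m+1$.

On $(m,m+1)$ we have $i\partial_tY=HY+N(Y)+Q$, where
$$Q=-i\nu(w+\tilde w)+v\delta_1+\sum_k(B_k-B)D_k-B\tilde w-\big[N(U+E)-N(U)-BE\big].$$
We bound these terms in $\|\cdot\|_*$. Here $R$ refers to the current stage. Between stages only the first and last terms are present, with $U=0$.

The first term is at most $Cb\epsilon^{5\gamma x_0}$, by (4.5). The second is at most $2\epsilon^{\gamma R/2}$, by (6.1).

On $[t_{k+1},t_{k+2}]$ we have $|U_k-U_{k+1}|\le LT\epsilon^{2R}$. By (5.2), the third term is at most $LT\epsilon^{2R-(1+\gamma)R}$.

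During the stage $\|\tilde w\|\le\epsilon^{2R}$. Indeed, the current source obeys (6.3), and the earlier sources contribute at most $\int_{t_0/2}^\infty\mathcal D$, by Lemma 4.1. So the fourth term is at most $L\epsilon^{(1-\gamma)R}$.

The bracket is pointwise at most $2^{2p+1}(|U|^{2p-1}|E|^2+|E|^{2p+1})$. By (5.2) and (7.2), its norm is at most
$$L\epsilon^{0.39R}+C(2C_1b)^{2p+1},$$
and $2C_1b<1$ by the choice of $\sigma$.

On the disc of radius $1/2$, the map $N$ has Lipschitz constant at most $1$. So Gronwall's inequality gives
$$\|S_1Z_m-Y((m+1)-)\|_*\le C(\epsilon)\sup\|Q\|_* .$$
The right side is at most $\sigma_1b/2$ once $x_0$, then $p$, then $R$ are large. Together with (2.2) and $\sigma\le\sigma_1/2$, this proves (7.1). $\square$

*Conclusion.*

Call a word $a_0\dots a_m$ *regular* if its states are defined and (7.1) holds at each index up to $m$. For a regular word put
$$e_m=\chi_0\cdot\big(b^{-1}\hat\Xi_m-a_m\big),$$
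extended $2\pi$-periodically. For all other words put $e_m=0$. Take the infinite word given by Lemma 3.1.

If its first $m$ letters form a regular word, then (3.1) says that $\Xi_0,\dots,\Xi_{m-1}$ are balanced. By Lemma 7.1 and Proposition 2.1, its first $m+1$ letters also form a regular word. By induction all its initial words are regular, and $\|Z_m\|\le b/\sigma$ for every $m$. Let $u$ be the solution supplied by Proposition 2.1. It satisfies (i).

Let $t=t_n$ be the middle of a stage, so that $t\le\epsilon^{-3R}$. At this time $U$ is a unimodular multiple of $\Phi_b$. It has mass at least $b^2$, and by (5.2) its mass in $x<R/2$ tends to $0$ as $R\to\infty$. On $x\ge R/2$, both $E$ and $Z(t)-Z_t$ tend to $0$ in $\ell^2$. This follows from (7.2) and from $\|Z(t)-Z_t\|_*\le b$. Hence, for all late stages,
$$\sum_{x\ge R/2}|u_x(t)|^2\ge\frac{b^2}2,\qquad\frac R2\ge\frac{\log t}{6|\log\epsilon|}.$$
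Since $\|u(0)\|^2\le3$, this proves (ii) with $\kappa=b^2/6$. Undoing the translation of $V$ shifts $x$ by a constant, which does not affect (ii) for large $t$. The Corollary follows at once from (ii). $\square$

## 8. Appendix: localization estimates

The proof is the fractional moment method of Aizenman and Molchanov [AM], which is elementary in one dimension.

**Lemma A.** *Let $\epsilon$ be small and $\pi_0>0$. There is $C_0$, independent of $x_0$, such that (L) holds with probability at least $1-\pi_0$.*

**Proof.** Let $G$ be the resolvent of $A$ or of $H_X$ at $\mu\in\Gamma_\tau$. Let $G_j$ be the resolvent of the same operator restricted to the sites $\ge j$. The numerical ranges lie at distance at least $1/(2\tau)$ from $\Gamma_\tau$, so these resolvents exist and $\|G\|\le2\tau$. For $x\le y$,
$$G(y,x)=G(x,y)=G(x,x)\prod_{j=x+1}^y\big(-\epsilon G_j(j,j)\big).$$

We have $G(x,x)=(V_x-\zeta)^{-1}$, where $\zeta$ does not depend on $V_x$. Likewise $G_j(j,j)=(V_j-\zeta_j)^{-1}$, where $\zeta_j$ depends only on the sites to the right of $j$. Put $s=1-\gamma/2$. Since the density is bounded,
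$$C_s=\sup_{\zeta\in\mathbb C}\mathbb E|V_0-\zeta|^{-s}<\infty .$$
Integrating over $V_x,V_{x+1},\dots,V_y$ in this order gives
$$\mathbb E|G(x,y)|^s\le C_s(C_s\epsilon^s)^{|x-y|}.$$
Take $\epsilon$ so small that $C_s\le\epsilon^{-\gamma/2}$. Since $|G|\le(2\tau)^{\gamma/2}|G|^s$,
$$\mathbb E\int_{\Gamma_\tau}|G(x,y)|\,|d\mu|\le C\tau^{\gamma/2}\epsilon^{(1-\gamma)|x-y|}.$$

For $A$, sum these integrals over $x$, $y$ and dyadic $\tau$, with the weights
$$\tau^{-\gamma}(x+y)^{-4}\epsilon^{-(1-\gamma)|x-y|}.$$
For $H_X$, use $X^{-4}$ in place of $(x+y)^{-4}$ and sum also over $X$. The expectations are finite, uniformly in $x_0$. Markov's inequality then gives the second bound in (L), together with its analogues for all $x,y$ and for $H_X$.

The other two bounds follow from Cauchy's formula on $\Gamma_\tau$, with $\tau$ dyadic and $1+t\le\tau\le2(1+t)$. On this contour $|e^{-i\mu t}|\le e$. The kernel of $e^{itH_X}$ is the complex conjugate of that of $e^{-itH_X}$. $\square$
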